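# An Onsager theorem for planar Euler flows without pressure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the regularity threshold for rigidity of the two-dimensional incompressible Euler equations with zero pressure. Every continuous solution in $L^3_tB^s_{3,\infty}$ with $s>1/3$ is a shear flow. For every $s<1/3$ there are continuous solutions in $C_tB^s_{3,\infty}$ that satisfy the local energy inequality and strictly dissipate energy. In particular, the $L^3$-based strong Onsager conjecture holds in two dimensions, with continuous velocity and zero pressure. Steady solutions have no such threshold: they are rigid in $L^2_{\rm loc}$, which answers a question of Tione in the negative.

## 1. Introduction

We study distributional solutions of

$$\partial_tu+\operatorname{div}(u\otimes u)=0,\qquad \operatorname{div}u=0 \tag{1}$$

on $\mathbb R^2$ or $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. These are the incompressible Euler flows with zero pressure. The obvious examples are the *shear flows*

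$$u(t,x)=c\,\xi+g(\xi\cdot x-ct)\,\xi^\perp,\qquad |\xi|=1 .$$

Drivas and Isett asked what regularity forces a solution to be a shear flow (see [T]). We show that this question has the same critical exponent as the question of whether the dissipation $\mathcal D$ in

$$\partial_t\tfrac12|u|^2+\operatorname{div}\big(\tfrac12|u|^2u\big)=-\mathcal D \tag{2}$$

can be a nonzero nonnegative measure. The condition $\mathcal D\ge0$ is the *local energy inequality*. Recall that $f\in B^s_{3,\infty}$ means $f\in L^3$ and $\|f(\cdot+y)-f\|_{L^3}\le C|y|^s$.

### Previous results

*Zero pressure.* Tione [T] proved that steady solutions in $L^3_{\rm loc}(\mathbb R^2)$ are shear flows. He expected the exponent 3 to be sharp, and asked for nonzero $L^p$ solutions in a disc, tangent to the boundary, when $p<3$. For time-dependent $C^\alpha$ solutions, [T] reports unpublished results of Drivas and Isett: solutions are shear flows if $\alpha>2/3$, are unique if $\alpha>1/2$, and are flexible for small $\alpha$.

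*Arbitrary pressure.* Energy is conserved, even locally, in $L^3_tB^s_{3,\infty}$ for $s>1/3$ [CET, DR]. Conservation fails in $C^{1/3-}$, by Isett [I1] in three dimensions and Giri–Radu [GR] in two; see also [DLY]. These constructions do not give the local energy inequality. The *strong* Onsager conjecture asks for dissipative solutions that do satisfy it.

On $\mathbb T^3$, continuous examples were built by Isett [I2], and by De Lellis–Kwon [DK] in $C^{1/7-}$. Giri, Kwon and Novack [GKN] proved the $L^3$-based conjecture on $\mathbb T^3$, with solutions in $C_t(B^s_{3,\infty}\cap L^{1/(1-3s)})$ for $s<1/3$. Their theorem does not give bounded velocities. In two dimensions, bounded examples are known [DS1, GK], but I know of none with regularity near $1/3$.

### New results

**Theorem A (flexibility).** *Let $0<s<1/3$. There are bounded, uniformly continuous solutions $u,\tilde u$ of (1) on $\mathbb R\times\mathbb T^2$, both in $C(\mathbb R;B^s_{3,\infty}(\mathbb T^2))$, such that:*

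1. *$u$ satisfies (2) with a nonzero measure $\mathcal D\ge0$ supported in $[-1,1]\times\mathbb T^2$. In particular, $u$ is not a shear flow.*
2. *$\tilde u$ satisfies (2) with $\mathcal D=0$, and $\tilde u=u$ for $t\le-1$.*

Extending $u$ trivially in the other variables gives the $L^3$-based strong Onsager theorem on $\mathbb T^d$ for every $d\ge2$, with continuous velocity and zero pressure. The proof is independent of [GKN].

**Theorem B (rigidity).** *Let $J$ be an open interval and $s>1/3$. Every continuous solution of (1) on $J\times\mathbb R^2$ that is locally in $L^3_tB^s_{3,\infty}$ is a shear flow.*

No growth condition is needed. For Hölder solutions, Theorem B lowers both exponents $2/3$ and $1/2$ to $1/3$.

**Theorem C (steady flows).** *Suppose $\operatorname{div}u=0$ and $\operatorname{div}(u\otimes u)=0$ in an open set $\Omega\subset\mathbb R^2$.*

1. *If $\Omega=\mathbb R^2$ and $u\in L^2_{\rm loc}$, then $u$ is a shear flow.*
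2. *If $\Omega$ is bounded and convex, $u\in L^2(\Omega)$, and $\int_\Omega u\cdot\nabla\eta=0$ for all $\eta\in C_c^\infty(\mathbb R^2)$, then $u=0$.*

We do not treat the endpoint $s=1/3$. The strong Onsager conjecture in Hölder spaces remains open.

### Method

The proof of Theorem A uses piecewise constant subsolutions. On each piece, Galilean invariance removes the background flow exactly, so there are no transport errors. One step multiplies the unresolved velocity amplitude by $\delta$ and the size of the pieces by about $\delta^3$, which is Kolmogorov's scaling. Continuity is restored by a cruder construction in thin layers around the jumps, at negligible cost.

Several ingredients have earlier sources. Subsolutions and partitions in velocity space come from De Lellis–Székelyhidi [DS1, DS2]. The energy flux is treated as an unknown in [I2, GK]. Counting pieces to obtain fractional regularity follows Rüland–Zillinger–Zwicknagl [RZZ]. The alternation of directions resembles [CHI], and the matrix decomposition in Lemma 5 is Nash's [N]. Theorem B uses a degree argument in the spirit of Kirchheim [Ki], together with a theorem of Korobkov [Ko].

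## 2. States and coverings

### States

A *state* is a triple $Z=(u,M,Q)$ with $u,Q\in\mathbb R^2$ and $M$ a symmetric $2\times2$ matrix. Put

$$R=M-u\otimes u,\qquad q=Q-(\operatorname{tr}M)u-2Ru .$$

If $R=0$ and $q=0$, then $M=u\otimes u$ and $Q=|u|^2u$. We use the linear system

$$\operatorname{div}u=0,\qquad\partial_tu+\operatorname{div}M=0,\qquad\partial_t\operatorname{tr}M+\operatorname{div}Q=0. \tag{3}$$

It is invariant under space-time translations and dilations, orthogonal changes of spatial axes, and the scaling $Z\mapsto(au,a^2M,a^3Q)(at,x)$. It is also invariant under the Galilean change $Z\mapsto Z^v(t,x-tv)$, where $Z^v$ has velocity $u+v$ and the same $R,q$. The map $Z\mapsto Z^v$ is affine:

$$M^v=M+u\otimes v+v\otimes u+v\otimes v,\qquad Q^v=Q+2Mv+|v|^2u+(\operatorname{tr}M^v)v .$$

For every scalar function $\varphi(t,x)$, the following fields solve (3). Subscripts on $\varphi$ denote derivatives.

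$$
\begin{aligned}
A_1\varphi&=\Big((-\varphi_{12},\varphi_{11}),\ \begin{pmatrix}2\varphi_{t2}&-\varphi_{t1}\\-\varphi_{t1}&0\end{pmatrix},\ (0,-2\varphi_{tt})\Big),\\
A_2\varphi&=\Big(0,\ \begin{pmatrix}\varphi_{22}&-\varphi_{12}\\-\varphi_{12}&\varphi_{11}\end{pmatrix},\ (-\varphi_{t1},-\varphi_{t2})\Big),\\
A_3\varphi&=\big(0,\ 0,\ (-\varphi_{12},\varphi_{11})\big).
\end{aligned}
$$

The homogeneous second-order constant-coefficient operators that map scalar functions to solutions of (3) form a finite-dimensional space. Fix a basis $(\mathcal A_i)$ of it and write $\mathcal A\Phi=\sum_i\mathcal A_i\Phi_i$. A perturbation made with $A_1,A_2,A_3$ in any of the above frames then has the form $\mathcal A\Phi$ in the original frame.

We need two classes of states. Write $Z\in\mathcal I(a,\alpha)$ if

$$\|a^{-2}R-\mathrm{Id}\|+a^{-3}|q|\le\alpha ,$$

with the operator norm. Write $Z\in\mathcal S(a,b;\alpha,\beta)$ if, in some orthonormal axes, $R=\operatorname{diag}(\lambda_1,\lambda_2)$ and

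$$|a^{-2}\lambda_2-1|+a^{-3}|q_2|\le\alpha,\qquad |b^{-2}\lambda_1-1|+b^{-3}|q_1|\le\beta .$$

Note that $\mathcal S(a,a;\alpha,\beta)\subset\mathcal I(a,\alpha+\beta)$.

### Coverings

For $P\subset\mathbb R\times\mathbb R^2$, let $P_t$ be its slice at time $t$. The planes $t=\text{const}$ are called *horizontal*.

A *shape* is an open parallelepiped $E$ with no horizontal face. It is *$K$-regular* if $B_{1/K}\subset E\subset B_K$. A translate of $\ell E$ is a *copy of size $\ell$*. A countable family $\mathcal F$ of disjoint copies of shapes *fills* $P$ if they lie in $P$ and cover almost all of every slice $P_t$. For $0<\theta<1$, its *cost* is

$$|\mathcal F|_\theta=\sup_t\sum_{F\in\mathcal F,\ F_t\ne\emptyset}\ell(F)^{2-\theta}.$$

Costs multiply: if each $F\in\mathcal F$ is filled at cost at most $C\ell(F)^{2-\theta}$, the resulting family costs at most $C|\mathcal F|_\theta$.

**Lemma 1.** *Let $P$ be a bounded open convex polyhedron with inradius at most $H$. Suppose that*

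$$|\{x\in P_t:\operatorname{dist}((t,x),\partial P)\le\rho\}|\le\Lambda\rho\qquad\text{for all }t,\rho .$$

*Then $P$ can be filled by copies of any given $K$-regular shape, with cost at most $C(K,\theta)\Lambda H^{1-\theta}$ for every $\theta<1$.*

*Proof.* Take nested dyadic tilings by copies of the shape, and select the maximal tiles contained in $P$. They fill $P$, because tile boundaries have null slices.

A selected tile of size $\ell$ has $\ell\le KH$ and lies within distance $C\ell$ of $\partial P$. The tiles of this size that meet a given time lie in a time interval of length $C\ell$. Their total volume is therefore at most $C\Lambda\ell^2$, so there are at most $C\Lambda/\ell$ of them. Sum over dyadic $\ell$. ∎

We will use the following bound on $\Lambda$. If $P$ has boundedly many faces, their unit normals have spatial parts of length at least $\mu$, and the slices of $P$ have diameter at most $L$, then we may take

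$$\Lambda=CL/\mu . \tag{4}$$

Our reference shape is

$$\mathsf D=\{|x_1|<1,\ |t|+|x_2|<1\}.$$

An *$a$-cell* with size $\ell$ and velocity $v$ is a translate of $\{(t,x):(at,x-tv)\in\ell\mathsf D\}$. It is *adapted* to a field $Z$ if $Z$ is constant on it and has velocity $v$ there.

## 3. Reducing the stress inside a cell

Write $y=(t,x_2)$.

**Lemma 2.** *Let $\frac12\le w_+,-w_-\le2$, $0<\gamma\le\frac1{100}$ and $N\in\mathbb N$. There is $\varphi\in C^1(\mathbb R^3)$, vanishing outside $\mathsf D$, and a subdivision of $\mathsf D$ into at most $CN$ convex polyhedra without horizontal faces, such that $\varphi$ is quadratic on each piece and $|\nabla_y^2\varphi|\le C\gamma$. Each piece is of one of two types:*

- *finished: $\varphi_{11}\in\{w_+,w_-\}$ and $\nabla_y\varphi_1=0$;*
- *unfinished: $|\varphi_{11}|+|\nabla_y\varphi_1|\le C\gamma$.*

*Fill each piece, by Lemma 1, with copies of its own $K$-regular shape. Then the finished pieces cost at most $C(K,\theta)\gamma^{-1}N^\theta$ in total, and the unfinished pieces at most $C(K,\theta)\gamma^{-2}N^{\theta-1}$.*

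*Proof.* Let $d_1,\dots,d_4$ be the four functions $1\pm t\pm x_2$. Consider the seven affine functions

$$f_0=0,\qquad f_+=w_+(x_1+1/N),\qquad f_-=w_-x_1,\qquad f_i=\gamma(d_i+ix_1)\quad(1\le i\le4).$$

For $-1/N\le x_1\le0$, put

$$\psi=\max\{f_0,\min(f_+,f_-,f_1,\dots,f_4)\}.$$

This vanishes at both ends of the interval, and wherever $\min_i d_i\le0$. Extend $\psi$ oddly in $x_1$ to $|x_1|\le1/N$, and set $\varphi=\int_{-1/N}^{x_1}\psi$. Then $\varphi$ is even in $x_1$ and vanishes at $x_1=\pm1/N$. Stack $N$ translates of this layer to cover $|x_1|\le1$.

For any two of the seven functions we have

$$\partial_1(f-f')\ne0,\qquad |\nabla_y(f-f')|\le C\min\{\gamma,|\partial_1(f-f')|\}.$$

So each plane $f=f'$ is a graph $x_1=X(y)$ of bounded slope, and $\nabla_y\psi$ jumps across it by $O(\gamma)$. Hence $\nabla_y\varphi=\int\nabla_y\psi\,dx_1$ is continuous and $|\nabla^2_y\varphi|\le C\gamma$.

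Cut the half-layer by the planes $f=f'$. Cut it also by the planes parallel to the $x_1$-axis that contain a line on which three of the functions agree. Reflect this subdivision to the other half-layer. The sequence of affine pieces of $\psi(\cdot,y)$ changes only when three functions agree, so $\varphi$ is quadratic on each resulting polyhedron. A piece is finished if $f_+$ or $f_-$ is active on it. Otherwise it is unfinished.

Next we bound the normals. The functions $f_0,f_+,f_-$ never all agree. For any other triple, the cutting plane has equation $\det[1,\partial_1f,f|_{x_1=0}]=0$, with one row for each function. Its $t$-coefficient is $O(\gamma)$. Its $x_2$-coefficient is, up to sign, twice the area of the triangle formed by the three spatial gradients. These gradients are among $(0,0)$, $(w_\pm,0)$ and the four points $(i\gamma,\pm\gamma)$, in which each sign occurs twice. The area is therefore at least $c\gamma^2$. Thus (4) applies with $\mu=c\gamma$.

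Every piece has $H\le C/N$ and $\Lambda\le C/\gamma$. The unfinished pieces lie in $\{\min_i d_i\le C/(\gamma N)\}$. Their slices have diameter at most $C/(\gamma N)$, so for them $\Lambda\le C/(\gamma^2N)$. Lemma 1 now gives both cost bounds. ∎

**Proposition 3.** *Let $0<\kappa\le\frac1{100}$, and let $1/\delta\ge4$ be an integer. Let $E$ be an $a$-cell of size $\ell$ adapted to a constant state $Z$. Assume one of the following:*

*(i) $Z\in\mathcal I(a,\frac1{10})$, $b=a$ and $c=\delta a$;*

*(ii) $Z\in\mathcal S(a,b;\frac15,\kappa)$, $b=\delta a$ and $c\in\{\delta a,\delta^2a\}$.*

*Then there are $\Phi\in W^{2,\infty}$, vanishing outside $E$, and a family $\mathcal F$ of $b$-cells filling $E$, with the following properties.*

- *On each cell, $\Phi$ is quadratic. The cells are adapted to $Z'=Z+\mathcal A\Phi$, and $|u'-u|\le Ca$.*
- *In case (i), $Z'\in\mathcal S(b,c;\frac15,\kappa)$ on the cells, and $|\mathcal F|_\theta\le C(\theta,\kappa,\delta)\,\ell^{2-\theta}$.*
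- *In case (ii), $Z'\in\mathcal S(b,c;2\kappa,\kappa)$ on the cells, and $|\mathcal F|_\theta\le C(\theta,\kappa)\,\delta^{-3\theta}\ell^{2-\theta}$.*

*The cost bounds hold for all $\theta<1$. The bound on $\nabla^2\Phi$ depends only on $a$ and on a bound for $|u|$.*

*Proof.* By scaling, assume $a=\ell=1$. Put $h=\delta^3$. In both cases

$$h\le b^3,\qquad h^2\le c^3. \tag{5}$$

For a state $Y$, use coordinates that move with its velocity and in which $R=\operatorname{diag}(\lambda_1,\lambda_2)$ with $\lambda_1\le\lambda_2$. A *$Y$-slab* of size $l$ is a translate of

$$\{|x_1|<hl,\ |t|+|x_2|<l\}$$

in these coordinates. Fill $E$ by suitably rotated copies of $\mathsf D$, and cut each into $1/h$ $Z$-slabs. These slabs form generation 1. They cost at most $C_\theta/h$.

**The basic move.** Consider a $Y$-slab of generation $j$ and size $l$, centred at the origin. We will maintain the bound $|\lambda_2-1|+|q_2|\le\frac14$. Set

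$$\nu=\lambda_2-c^2,\qquad\sigma=q_2/\nu,\qquad k=\lambda_1+3c^2+\sigma^2+\nu .$$

The roots $w_\pm$ of $w^2=\sigma w+\nu$ satisfy $\frac12\le\pm w_\pm\le2$. Take $\varphi$ from Lemma 2 with

$$\gamma=\gamma_j=c_0\kappa j^{-2},\qquad N=2^j,$$

where $c_0$ is a small absolute constant. Add to $Y$ the field

$$(A_1+\sigma A_2+kA_3)\Big[(hl)^2\varphi\Big(\frac tl,\frac{x_1}{hl},\frac{x_2}l\Big)\Big].$$

On a piece where $\varphi_{11}=w$, the new state is

$$u=(O(\gamma h),w),\qquad M=\begin{pmatrix}\lambda_1+O(\gamma h^2)&O(\gamma h)\\O(\gamma h)&\lambda_2+\sigma w\end{pmatrix},$$

$$Q=\big(q_1+O(\gamma h),\ q_2+kw+O(\gamma h^2)\big).$$

On a finished piece, the terms written $O(\gamma h)$ vanish. Since $w^3=(\sigma^2+\nu)w+\sigma\nu$, we obtain

$$R=\operatorname{diag}\big(\lambda_1+O(\gamma h^2),\,c^2\big),\qquad q=\big(q_1,\,O(\gamma h^2)\big). \tag{6}$$

Fill this piece by slabs with the same axes and with velocity $(0,w)$. We call them *finished slabs* and do not perturb them again.

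On an unfinished piece, $w=O(\gamma)$. The quantities $u_1,R_{11},R_{12},q_1$ change by $O(\gamma h)$, and $u_2,R_{22},q_2$ change by $O(\gamma)$. Fill this piece by slabs for its new state. These belong to generation $j+1$.

**Control of the states.** In case (i), passing to an unfinished piece increases $\|R-\mathrm{Id}\|+|q|$ by at most $C\gamma_j$.

In case (ii) we have $\lambda_2-\lambda_1\ge\frac12$, so the eigenvectors turn by an angle $O(\gamma_jh)$. In the new axes, $\lambda_1$ and $q_1$ have changed by $O(\gamma_jh)$, while $\lambda_2$ and $q_2$ have changed by $O(\gamma_j)$. By (5), both errors in the definition of $\mathcal S$ increase by at most $C\gamma_j$.

Choose $c_0$ so that these increments, together with the normalized errors in (6), sum to at most $\kappa$. This maintains the bounds used above. By (5) and (6), the finished states lie in the asserted classes, with the two axes exchanged. The total change of velocity is at most $2+C\sum_j\gamma_j$.

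**Cost.** Use the stretched coordinates $(t,x_1/h,x_2)$ of a slab. In case (ii), the shapes that fill its pieces are $K$-regular with an absolute $K$, because the rotation angle and the change in $u_1$ are $O(h)$. In case (i), they are $K$-regular with $K=K(\delta)$.

By Lemma 2, generation $j$ costs at most $(C_\theta/h)\,\pi_j$, where

$$\pi_j=\prod_{i<j}C(K,\theta)\,\gamma_i^{-2}\,2^{-i(1-\theta)} .$$

These numbers decay faster than any exponential. So the finished slabs of all generations fill $E$, and their total cost is at most

$$\frac{C_\theta}h\sum_j\pi_j\,C(K,\theta)\,\gamma_j^{-1}2^{j\theta}\le\frac{C(K,\theta,\kappa)}h .$$

The partial sums of the potentials have uniformly bounded Hessians, because $\sum_j\gamma_j<\infty$ and each point is finished at most once. They are eventually constant on each finished slab. Their limit is $\Phi$.

It remains to fill the finished slabs by $b$-cells. In comoving coordinates with time $\tau=bt$, the $b$-cells are copies of $\mathsf D$, and a slab of size 1 is

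$$\{|x_1|<h,\ |\tau|/b+|x_2|<1\}.$$

Lemma 1 applies with $H=h$ and $\Lambda\le C(1+h/b)\le C$. This multiplies the cost by $C_\theta h^{1-\theta}$. The total is $C(K,\theta,\kappa)h^{-\theta}$, as claimed. ∎

**Corollary 4.** *Fix $\theta<1$ and $0<\kappa\le\frac1{100}$. There is $\varepsilon\in(0,\frac12)$ with the following property. Let an $a$-cell of size $\ell$ be adapted to a state in $\mathcal I(a,\frac1{10})$. A perturbation as in Proposition 3, changing the velocity by at most $Ca$, produces a filling $\mathcal F$ by adapted $\varepsilon a$-cells with states in $\mathcal I(\varepsilon a,3\kappa)$, such that*

$$\varepsilon^3|\mathcal F|_\theta\le\tfrac14\ell^{2-\theta},\qquad |\mathcal F|_{\theta'}\le C_{\theta'}\ell^{2-\theta'}\quad\text{for all }\theta'<1 .$$

*Proof.* Apply case (i) once. Then apply case (ii) $m$ times, with $c=\delta b$ in the first $m-1$ applications and $c=b$ in the last. With $\varepsilon=\delta^m$, the final states lie in $\mathcal S(\varepsilon a,\varepsilon a;2\kappa,\kappa)$, and

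$$\varepsilon^3|\mathcal F|_\theta\le C(\theta,\kappa,\delta)\big(C(\theta,\kappa)\,\delta^{3(1-\theta)}\big)^m\ell^{2-\theta}.$$

Choose $\delta$ so that the bracket is at most $\frac12$, and then choose $m$ large. ∎

## 4. Continuity and the proof of Theorem A

Mollifying the jumps creates new stress in thin layers. The next lemma removes it.

Let $r>0$ be a small parameter. A smooth function, $\mathbb Z^2$-periodic in $x$, has *scale $r$* if $|\nabla^j_{t,x}f|\le C_jr^{-j}$ for all $j\ge0$, with $C_j$ independent of $r$.

**Lemma 5.** *There is an absolute constant $\kappa\in(0,\frac1{100}]$ with the following property. Let $Z$ be a field of states of scale $r$ such that*

$$R\ge(1-3\kappa)\mathrm{Id},\qquad \|R\|+|q|\le K .$$

*For small $r$ there is $\Psi$, with $r^{-2}\Psi$ of scale $r$, such that $Z'=Z+\mathcal A\Psi$ lies in $\mathcal I(1,\frac1{20})$ everywhere and $|u'-u|\le C(K)$. Moreover, $\Psi$ vanishes near every point where $Z\in\mathcal I(1,3\kappa)$.*

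*Proof.* **A profile.** Choose $F\in C_c^\infty(0,\frac12)$ with $\int F=0$, $\int F^2=1$ and $S:=\int F^3\ge1$. For $g\in\mathbb R$, put $L=1+g^2$ and let $\beta\in(0,\frac\pi2)$ solve $\cos^3\beta-\sin^3\beta=g/(S\sqrt L)$. Extend

$$\Gamma(g,\vartheta)=\sqrt L\,\big[\cos\beta\,F(L\vartheta)-\sin\beta\,F(L(\vartheta-\tfrac12))\big]$$

periodically from $\vartheta\in[0,1]$. Then $\Gamma$ is smooth and $|\Gamma|\le C(1+|g|)$. Its first three moments in $\vartheta$ are $0$, $1$ and $g$.

**One wave.** Let $\xi$ be a unit vector with rational direction, and let $\tau=\xi^\perp$. Let $\chi\ge0$ and $g$ have scale $r$. We claim that for every $\eta>0$, a perturbation supported in $\operatorname{supp}\chi$ achieves

$$
\begin{aligned}
u'&=u+W\tau+O(\eta),\qquad |W|\le C\chi(1+|g|),\\
R'&=R-\chi^2\,\tau\otimes\tau+O(\eta),\\
q'&=q-\chi^3g\,\tau-2W(\tau\cdot R\xi)\,\xi+O(\eta).
\end{aligned} \tag{7}
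$$

The constants in $O(\eta)$ depend only on the sup norms of $Z$, $\chi$ and $g$. The potential divided by $r^2$, and hence the new state, will have scale $r$.

Suppose first that $|u\cdot\xi-c|\le2\eta$ on $\operatorname{supp}\chi$ for some constant $c$. Use the axes $\xi,\tau$, moving with velocity $c\xi$, so that $u_1=O(\eta)$. Treating $\vartheta$ as a parameter, add to $u_2$, $M_{22}$ and $Q_2$ the quantities

$$W=\chi\Gamma(g,\vartheta),\qquad W_M=2u_2W+W^2-\chi^2,\qquad W_Q,$$

respectively. This gives the formulas for $u'$, $R'$ and $q_1'$ in (7). It also gives

$$q_2'=q_2+W_Q+\big[-(\operatorname{tr}M)W-W_M(u_2+W)-2(R_{22}-\chi^2)W+2\chi^2u_2\big]+O(\eta).$$

The bracket has $\vartheta$-mean $-\chi^3g$. Choose $W_Q$ to cancel its oscillating part.

All three increments have mean zero in $\vartheta$. Let $\widehat W,\widehat W_M,\widehat W_Q$ be their mean-zero second antiderivatives in $\vartheta$, evaluated at $\vartheta=\lambda x_1$. The field

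$$\lambda^{-2}\big(A_1\widehat W+A_2\widehat W_M+A_3\widehat W_Q\big)$$

realizes the increments up to an error $O(1/(\lambda r))$. Choose $\lambda\in[C_\eta/r,2C_\eta/r]$ with $\lambda\xi\in\mathbb Z^2$, where $C_\eta$ is large. This proves the claim in the special case.

In general, take smooth functions $\omega_j\ge0$, supported in $((j-1)\eta,(j+1)\eta)$, with $\sum_j\omega_j^2=1$. Evaluate them at the given $u\cdot\xi$. For each of the finitely many relevant $j$ in turn, apply the special case with $c=j\eta$, with $\chi\omega_j$ in place of $\chi$, and with $g/\sum_i\omega_i^3$ in place of $g$. Each application changes $u\cdot\xi$ by as little as we wish, and at most two act at any point. This proves (7).

**Removing the stress.** Put $\mu=\frac1{100}$. Choose cutoffs $\chi_1,\chi_2\in[0,1]$ that are smooth functions of the original $(R,q)$, such that:

- $\chi_2=0$ on $\mathcal I(1,4\kappa)$ and $\chi_2=1$ outside $\mathcal I(1,5\kappa)$;
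- $\chi_1=0$ on $\mathcal I(1,6\kappa)$ and $\chi_1=1$ outside $\mathcal I(1,7\kappa)$.

For small $\kappa$, the matrices $R-(1-\mu)\mathrm{Id}$ lie in a compact set of positive definite matrices. Each such matrix lies inside an open cone spanned by three matrices $\tau\otimes\tau$ with rational directions. A partition of unity by squares therefore gives a finite decomposition

$$R-(1-\mu)\mathrm{Id}=\sum_k\alpha_k(R)^2\,\tau_k\otimes\tau_k$$

with smooth $\alpha_k\ge0$. We can arrange that only one fixed triple of directions is used when $\|R-\mathrm{Id}\|\le7\kappa$.

Apply (7) for each $k$, with $\chi=\chi_1\alpha_k$ and $g=0$. The resulting state has

$$R^*=(1-\chi_1^2)R+\chi_1^2(1-\mu)\mathrm{Id}+O(\eta),\qquad |q^*|\le C(K).$$

Apply (7) twice more, with $\tau=e_2$ and then $\tau=e_1$. Each time take $\chi=\sqrt\mu\,\chi_2$ and $g=\mu^{-3/2}q\cdot\tau$, using the current $q$. Let $W,W'$ be these last two waves. The final state satisfies

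$$\|R'-\mathrm{Id}\|\le2\mu+7\kappa+O(\eta),$$

$$|q'|\le(1-\chi_2^3)|q^*|+2(|W|+|W'|)\,|R^*_{12}|+O(\eta).$$

Where the original state lies outside $\mathcal I(1,7\kappa)$, both cutoffs equal 1, and so $q'=O(\eta)$.

At the remaining points, all wave amplitudes are bounded by an absolute constant, and $|R_{12}^*|\le7\kappa+O(\eta)$. Also, $\chi_2<1$ implies $\chi_1=0$ and $|q^*|\le5\kappa+O(\eta)$. Hence $|q'|\le C\kappa+O(\eta)$, with $C$ absolute.

Choose $\kappa$ small, and then $\eta$ small. The total change of velocity is at most $C(K)$. ∎

### Returning to piecewise constant fields

We use a box spline. In the coordinates $(t,x_1,x_2)$, let $v_i=(1,i,i^2)$ for $0\le i\le4$. Let $\mathsf B$ be the density of $\sum_i s_iv_i$, where the $s_i$ are independent and uniform on $[0,1]$. Any three of the $v_i$ are linearly independent, so standard results [BHR, Chapters I–III] give:

- $\mathsf B$ is $C^1$ and compactly supported.
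- $\mathsf B$ is piecewise quadratic with respect to the planes through points of $\mathbb Z^3$ spanned by two of the $v_i$. None of these planes is horizontal.
- For every quadratic polynomial $p$, the function $\sum_{j\in\mathbb Z^3}p(j)\mathsf B(\cdot-j)-p$ is affine.

The last fact also follows from Poisson summation, since $\widehat{\mathsf B}$ vanishes to third order at every nonzero point of the dual lattice.

The local operator $S_\rho f(z)=\sum_jf(\rho j)\mathsf B(z/\rho-j)$ therefore preserves the Hessians of quadratics. Taylor's theorem gives

$$\|\nabla^2(S_\rho f-f)\|_\infty\le C\rho\|\nabla^3f\|_\infty . \tag{8}$$

### The iteration

Fix $\kappa$ from Lemma 5 and $\theta\in(3s,1)$. Take $\varepsilon$ from Corollary 4, and put $a_n=\varepsilon^n$. All objects below are periodic in $x$, and cells are counted modulo $\mathbb Z^2$.

We construct fields

$$Z_n=\big(0,\operatorname{diag}(1,1-e_n),0\big)+\mathcal A\Phi_n ,$$

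where $\nabla^2\Phi_n$ is bounded and $e_n=e_n(t,x_1)\in[0,\frac1{10}]$ is nondecreasing in $t$. Such a field satisfies the first two equations of (3), together with

$$\partial_t\operatorname{tr}M_n+\operatorname{div}Q_n=-\partial_te_n\le0. \tag{9}$$

We require the following.

**(a)** Space-time is filled by a family $\mathcal F_n$ of $a_n$-cells adapted to $Z_n$, whose cost is finite for every exponent $\theta'<1$. On each cell, $e_n$ is constant, $\Phi_n$ is quadratic, and $Z_n\in\mathcal I(a_n,\frac1{10})$.

**(b)** The velocity $u_n$ is within $a_n$ of a uniformly continuous field.

**(c)** The family $\mathcal F_{n+1}$ refines $\mathcal F_n$, and

$$|u_{n+1}-u_n|\le C(\varepsilon)a_n,\qquad a_{n+1}^3|\mathcal F_{n+1}|_\theta\le\tfrac12a_n^3|\mathcal F_n|_\theta .$$

Start with $\Phi_0=0$ and $e_0=\frac1{10}\mathbf 1_{\{t>\operatorname{dist}(x_1,\mathbb Z)\}}$. To obtain $\mathcal F_0$, cut space-time along the surfaces $2x_1\in\mathbb Z$, $x_2\in\mathbb Z$ and $t-\operatorname{dist}(x_1,\mathbb Z)\in\mathbb Z$, and apply Lemma 1.

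Now suppose that stage $n$ is given, and write $a=a_{n+1}$.

**Step 1: reduce the stress.** Apply Corollary 4 in every cell. We obtain $\bar\Phi$, $\bar Z$ and a family $\bar{\mathcal F}$ of $a$-cells with states in $\mathcal I(a,3\kappa)$. All its costs are finite, and

$$|\bar u-u_n|\le Ca_n,\qquad a^3|\bar{\mathcal F}|_\theta\le\tfrac14a_n^3|\mathcal F_n|_\theta .$$

**Step 2: smooth the jumps.** Mollify in space-time at scale $r$, and denote this by a subscript $r$. By (b), for small $r$ the oscillation of $\bar u$ on balls of radius $r$ is at most $Ca_n$. Galilean changes of state are affine, so they commute with averaging. Together with Jensen's inequality, this shows that $\bar Z_r$ satisfies

$$R\ge(1-3\kappa)a^2\,\mathrm{Id},\qquad\|R\|\le Ca_n^2,\qquad|q|\le Ca_n^3 .$$

Apply Lemma 5, rescaled to amplitude $a$, with $K=C\varepsilon^{-3}$. Put $\Phi^\sharp=\bar\Phi_r+\Psi$ and $e^\sharp=(e_n)_r$. The corresponding state lies in $\mathcal I(a,\frac1{20})$. Its velocity $u^\sharp$ is Lipschitz, and $|u^\sharp-u_n|\le C(\varepsilon)a_n$.

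In Steps 3 and 4, constants $C_n$ may depend on everything chosen so far, but not on $r$. In particular, $|\nabla^3\Phi^\sharp|+|\nabla e^\sharp|\le C_n/r$.

**Step 3: discretize.** Let $1/\rho$ be an integer. Put $\Phi_{n+1}=S_\rho\Phi^\sharp$ and

$$e_{n+1}(t,x_1)=e^\sharp\big((i+j)\rho,\,i\rho\big),\qquad i=\lfloor x_1/\rho\rfloor,\quad j=\lfloor(t-x_1)/\rho\rfloor .$$

The function $e_{n+1}$ is periodic in $x_1$ and nondecreasing in $t$. By (8), we can take $\rho$ comparable to a small $r$-independent multiple of $r$, so that

$$Z_{n+1}\in\mathcal I(a,\tfrac1{10}),\qquad|u_{n+1}-u^\sharp|\le a .$$

This gives (b) and the first bound in (c). Both $e_{n+1}$ and $\nabla^2\Phi_{n+1}$ are constant on the pieces of a fixed periodic arrangement of non-horizontal planes, dilated by $\rho$.

**Step 4: choose the new cells.** Let $E\in\bar{\mathcal F}$ have size $\ell$. At points of $E$ more than $3r$ from $\partial E$, Steps 2 and 3 change neither $e_n$ nor the Hessian of the potential. So, for a suitable $C_n$, if $\ell>2C_nr$ we can keep the concentric cell of size $\ell-C_nr$. Otherwise we keep nothing.

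Cut the rest of $E$ by the planes of Step 3 and by the face planes of the retained cell. Put $d=\min(\ell,r)$. The resulting convex pieces have diameter at most $C_nd$, and have boundedly many faces, all uniformly non-horizontal. At most $C_n\ell/d$ of them meet any given time. Fill each with adapted $a$-cells, using Lemma 1 and (4).

For any exponent $\theta'<1$, the additional cost inside $E$ is at most $C_{n,\theta'}\,\ell d^{1-\theta'}\le C_{n,\theta'}\,\ell^{2-\theta'}$. This proves (a).

Now fix $\theta'\in(\theta,1)$. Since $\ell d^{1-\theta}\le r^{\theta'-\theta}\ell^{2-\theta'}$, we have

$$|\mathcal F_{n+1}|_\theta\le|\bar{\mathcal F}|_\theta+C_n\,r^{\theta'-\theta}\,|\bar{\mathcal F}|_{\theta'} .$$

A sufficiently small $r=r_n\le2^{-n}/100$ gives (c). This completes the induction.

### The limit

By (b) and (c), $u_n$ converges uniformly to a bounded, uniformly continuous field $u$. By (a), $R_n$ and $q_n$ tend to zero uniformly. Thus $M_n\to u\otimes u$ and $Q_n\to|u|^2u$, and $u$ solves (1).

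By (9), equation (2) holds with $\mathcal D=\frac12\lim_n\partial_te_n\ge0$. Every $e_n$ equals $0$ for $t\le-1$ and $\frac1{10}$ for $t\ge1$. So $\mathcal D$ is supported in $[-1,1]\times\mathbb T^2$ and has mass $\frac1{20}$.

For the regularity, note that $w_n=u_{n+1}-u_n$ is constant on each cell of $\mathcal F_{n+1}$. A slice of a cell of size $\ell$ is a rectangle with sides at most $2\ell$. The points that leave it under translation by $y\in\mathbb R^2$ have area at most

$$C\min(\ell^2,\ell|y|)\le C\ell^{2-\theta}|y|^\theta .$$

Hence, for every $t$,

$$\|w_n(t,\cdot+y)-w_n(t,\cdot)\|_{L^3}^3\le C\,a_n^3\,|\mathcal F_{n+1}|_\theta\,|y|^\theta\le C\,2^{-n}|y|^\theta .$$

Summing in $n$ shows that $u(t)$ is bounded in $B^{\theta/3}_{3,\infty}$, uniformly in $t$. Since $s<\theta/3$, interpolation with uniform continuity gives $u\in C(\mathbb R;B^s_{3,\infty})$.

Finally, run the construction simultaneously from $\tilde e_0=0$, with the same $\mathcal F_0$ and the same parameters. Make identical choices on identical cells and pieces. Then $\tilde e_n=0$ for all $n$, so the limit $\tilde u$ has $\mathcal D=0$.

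Suppose that at stage $n$ the two constructions have the same cells meeting $\{t<T\}$, with the same states. Steps 1 and 4 act cell by cell, and Steps 2 and 3 have range at most $3r_n$. So the same holds at stage $n+1$ with $T-3r_n$ in place of $T$. It holds initially with $T=0$. Therefore $u=\tilde u$ for $t\le-1$. This proves Theorem A. ∎

## 5. Proof of Theorem B

Assume $[-t_0,t_0]\subset J$. Write $u_0=u(0,\cdot)$, and define $X_t(x)=x+tu_0(x)$ for all real $t$.

### Step 1: particles move freely

Let $u_\epsilon$ be a spatial mollification, and let $R_\epsilon=(u\otimes u)_\epsilon-u_\epsilon\otimes u_\epsilon$. Then

$$\partial_tu_\epsilon+u_\epsilon\cdot\nabla u_\epsilon=-\operatorname{div}R_\epsilon .$$

For a test function $\beta(t,x,v)\in C_c^\infty$, the chain rule gives

$$\Big|\int(\partial_t\beta+v\cdot\nabla_x\beta)(t,x,u_\epsilon)\,dx\,dt\Big|\le C\int_K(1+|\nabla u_\epsilon|)\,|R_\epsilon|$$

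for a compact set $K$. The estimates of [CET] are $\|R_\epsilon\|_{L^{3/2}(K)}\le C\epsilon^{2s}$ and $\|\nabla u_\epsilon\|_{L^3(K)}\le C\epsilon^{s-1}$. So the right side tends to zero.

The measures $\mu_t=(\mathrm{id},u(t))_\#dx$ therefore solve $\partial_t\mu+v\cdot\nabla_x\mu=0$. They depend continuously on $t$, so $\mu_t$ is the image of $\mu_0$ under $(x,v)\mapsto(x+tv,v)$. Their supports are the graphs of the continuous maps $u(t)$. It follows that, for $t\in J$,

$$X_t\text{ is an area-preserving homeomorphism of }\mathbb R^2,\qquad u(t,X_t(x))=u_0(x). \tag{10}$$

### Step 2: approximating boundary curves

Let $U$ be an open rectangle with sides parallel to the axes. We construct Lipschitz maps $u^n:\partial U\to\mathbb R^2$, converging uniformly to $u_0$, such that the winding number $w^n_t(y)$ of the curve $(\mathrm{id}+tu^n)|_{\partial U}$ about $y$ satisfies

$$\sup_n\|w_t^n\|_{L^1}<\infty\ \text{ for every real }t,\qquad\sup_n\|w^n_t\|_{L^\infty}<\infty\ \text{ for small }|t| . \tag{11}$$

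Parametrize a side parallel to the $x_1$-axis by $\sigma=x_1$, and write $u_0=(f,g)$ on it. With $L=1/t_0$, the injectivity of $X_t$ for $|t|\le t_0$ gives

$$g(\sigma)=g(\sigma')\quad\Longrightarrow\quad|f(\sigma)-f(\sigma')|\le L|\sigma-\sigma'| . \tag{12}$$

Define

$$H_n(\sigma,c)=\min_{\sigma'}\big\{f(\sigma')+L|\sigma-\sigma'|+n|c-g(\sigma')|\big\}.$$

This function is $L$-Lipschitz in $\sigma$ and $n$-Lipschitz in $c$. By (12) and compactness, $H_n(\sigma,g(\sigma))$ increases to $f(\sigma)$. The convergence is uniform by Dini's theorem.

Take a piecewise linear $g_n$ with $|g_n-g|\le n^{-2}$ and the same endpoint values as $g$. Add to $H_n$ an affine function of $\sigma$, tending to zero, so that

$$u^n(\sigma)=\big(H_n(\sigma,g_n(\sigma)),\,g_n(\sigma)\big)$$

equals $u_0$ at the endpoints. For large $n$, the modified $H_n$ is $(L+1)$-Lipschitz in $\sigma$. Treat the other sides in the same way, exchanging the coordinates where needed.

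To prove (11), fix $t\ne0$ and a generic point $y$. The angle swept about $y$ by the image of one side differs by at most $2\pi$ from $2\pi$ times its signed number of crossings of the ray $y+\mathbb R_+e_1$. Put $c=(y_2-x_2)/t$, where $x_2$ is the height of the side. The crossings occur where

$$g_n(\sigma)=c,\qquad\sigma+tH_n(\sigma,c)>y_1 .$$

On each interval where the inequality holds, the signs of the crossings alternate. So the swept angle is at most $2\pi(2+N(y))$ in absolute value, where

$$N(y)=\#\{\sigma:\sigma+tH_n(\sigma,c)=y_1\}.$$

If $|t|(L+1)<1$, then $N\le1$. For every $t$, the one-dimensional area formula gives $\int N\,dy_1\le C_U(1+|t|(L+1))$. For fixed $t$, the functions $w_t^n$ are supported in a fixed ball. This proves (11).

### Step 3: a degree formula for all times

For small $|t|$, the map $X_t$ preserves orientation and $X_t(\partial U)$ is null, by (10). Hence $w_t^n\to\mathbf 1_{X_t(U)}$ almost everywhere and boundedly. For every polynomial $P$, we get

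$$\lim_n\int P\,w_t^n\,dy=\int_UP(x+tu_0(x))\,dx . \tag{13}$$

By Green's formula, each integral on the left is a polynomial in $t$ of degree at most $\deg P+2$. The right side is also a polynomial in $t$. Convergence on an interval therefore implies (13) for every real $t$. By (11) and the Weierstrass theorem, (13) then holds for every continuous $P$.

### Step 4: conclusion

We claim that $u_0(U)\subset u_0(\partial U)$. Suppose instead that $v\in u_0(U)$ has distance $2\rho>0$ from $u_0(\partial U)$. For large $t$, the closed ball $\bar B(tv,t\rho)$ misses $X_t(\partial U)$. On this ball, $w_t^n$ equals a fixed integer $d(t)$ for all large $n$.

Apply (13) with $P(y)=\big(1-|y-tv|/(t\rho)\big)_+$. We obtain

$$\tfrac\pi3\,d(t)\,t^2\rho^2=\int_UP(X_t(x))\,dx\in(0,|U|\,] .$$

This is impossible for large $t$, which proves the claim.

By (12), the section at height $c$ of the image of a side under $u_0$ has length at most $L|\{g=c\}|$. This is zero for all but countably many $c$. So $u_0(\partial U)$ is null, and hence $u_0(\mathbb R^2)$ is null.

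Write $u_0=\nabla^\perp\psi$ with $\psi\in C^1(\mathbb R^2)$. We use Korobkov's theorem [Ko]: *if $\psi\in C^1(\mathbb R^2)$ and the range of $\nabla\psi$ has empty interior, then every point lies on a straight line along which $\nabla\psi$ is constant.*

If two of these lines cross, then every other line meets one of them, and $u_0$ is constant. Otherwise all the lines are parallel. In both cases $u_0$ depends only on $\xi\cdot x$ for some unit vector $\xi$. Incompressibility makes $u_0\cdot\xi$ constant, and (10) shows that $u$ is a shear flow. ∎

## 6. Proof of Theorem C

In both cases $\Omega$ is convex. The equation $\operatorname{div}(u\otimes u)=0$ therefore gives a convex function $\varphi\in W^{2,1}_{\rm loc}(\Omega)$ with

$$\nabla^2\varphi=u^\perp\otimes u^\perp .$$

Its gradient $F=\nabla\varphi$ is locally bounded.

**Step 1: a quartic estimate.** Let $\zeta$ be a radial mollifier that is positive exactly on $B_1$. Then

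$$\det\nabla^2\varphi_\epsilon(z)=\frac12\iint\zeta_\epsilon(z-x)\,\zeta_\epsilon(z-y)\,|u(x)\times u(y)|^2\,dx\,dy .$$

For compact $K\subset\Omega$, convexity gives $\int_K\det\nabla^2\varphi_\epsilon=|\nabla\varphi_\epsilon(K)|\le C_K$. Since $\zeta\le C\,\zeta*\zeta$, it follows that

$$G_\epsilon(x,h)=|u(x)\times u(x-\epsilon h)|$$

is bounded in $L^2(K\times B_1,\zeta(h)\,dx\,dh)$. It tends to zero in $L^1$, so it tends to zero weakly in $L^2$.

**Step 2: $F$ is transported by $u$.** We have

$$|\nabla F_\epsilon(x)\,u(x)|\le\int\zeta(h)\,|u(x-\epsilon h)|\,G_\epsilon(x,h)\,dh .$$

The factor $|u(x-\epsilon h)|$ converges strongly in $L^2$. By Step 1, the left side tends to zero in $L^1_{\rm loc}$. Using $\operatorname{div}u=0$, we conclude that

$$\operatorname{div}(\beta(F)u)=0\qquad\text{for all }\beta\in C_c^1(\mathbb R^2). \tag{14}$$

**Step 3: the streamlines are straight.** Choose a continuous weight $\omega>0$ with $\omega|u|\in L^1(\Omega)$, and let $m=F_\#(\omega|u|\,dx)$. Disintegration with respect to $F$ gives nonzero, locally finite vector measures $\nu_p$ such that

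$$u\,dx=\int\nu_p\,dm(p),\qquad|u|\,dx=\int|\nu_p|\,dm(p).$$

Here $\nu_p$ has direction $u/|u|$ and is concentrated on the convex set $C_p=\{x\in\Omega:p\in\partial\varphi(x)\}$. Testing (14) against a countable dense set of test functions shows that $\operatorname{div}\nu_p=0$ for $m$-almost every $p$.

Only countably many of the sets $C_p$ have interior, and $u=0$ almost everywhere on those. So $C_p$ lies in a line for $m$-almost every $p$. A divergence-free measure on a line is tangent to it and has locally constant density. Therefore $C_p$ is the full intersection of a line with $\Omega$, and

$$\nu_p=c_p\,\tau_p\,\mathcal H^1|_{C_p},$$

where $c_p>0$ and $\tau_p$ is a unit tangent vector.

**Step 4: the plane.** Let $\Omega=\mathbb R^2$, and take two such lines $C_p,C_{p'}$ with $p\neq p'$. The difference of the corresponding supporting affine functions of $\varphi$ is nonnegative on one line and nonpositive on the other. It is therefore constant on each, so both lines are perpendicular to $p-p'$. Thus $u$ is almost everywhere parallel to a fixed direction. Since $\operatorname{div}u=0$, it is a shear flow.

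**Step 5: bounded domains.** The boundary condition gives $u=\nabla^\perp\psi$ with $\psi\in H^1_0(\Omega)$. Take $\psi_k\in C_c^\infty(\Omega)$ converging to $\psi$ in $H^1$. Apply the one-dimensional Poincaré inequality on each chord $C_p$, and integrate in $p$:

$$\int_\Omega|\psi_k||u|\,dx\le\operatorname{diam}(\Omega)\int_\Omega|u\cdot\nabla\psi_k|\,dx\longrightarrow0 .$$

Hence $\psi\nabla\psi=0$ almost everywhere. So $\psi=0$ and $u=0$. ∎
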